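\documentclass[10pt,a4paper]{amsart}
\usepackage{a4}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\diver}{\nabla\cdot}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dm}[1]{\frac{\delta #1}{\delta m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
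\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Master equations with local Hamiltonians]{Global well-posedness of master equations with non-separable local Hamiltonians: the sharp growth range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the master equation of mean field games with non-degenerate individual noise and a non-separable Hamiltonian that depends locally on the density. Ambrose and M\'esz\'aros studied it for short time in Sobolev spaces of high order, and asked whether Lasry--Lions monotonicity makes the solution global. We show that it does not, and we find the exact growth under which it does. For monotone data with $-K(1+|p|+q^r)\le\cH(t,x,p,q)\le K(1+|p|^\gamma)$ and a bounded regularizing final cost, there is a unique global classical solution if $\gamma\le2$ and $\gamma'(1+1/r)\ge d+2$. For every other pair $(\gamma,r)$, in every dimension $d$, there are smooth monotone data for which no global classical solution exists. For short time no structural condition is needed. In both existence results the equation holds at all H\"older continuous densities in the domain of the solution.
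\end{abstract}

\maketitle

\section{Introduction}

Mean field games were introduced by Lasry and Lions \cite{LasLio} and by Huang, Malham\'e and Caines \cite{HuaMalCai} to describe Nash equilibria of differential games with very many agents. The \emph{master equation}, due to Lions \cite{Lio}, governs the value of such a game as a function of time, of the position of one agent, and of the distribution of all the others. Its characteristics are the solutions of the mean field games system.

When the data are nonlocal and regularizing in the measure, the theory is well developed. Global classical solutions exist under Lasry--Lions monotonicity \cite{CarDelLasLio,ChaCriDel} and under displacement monotonicity \cite{GanMesMouZha}, and short time solutions exist without monotonicity \cite{CarCirPor}. We refer to \cite{JacMes,MouZhaZho} for recent extensions. Much less is known when the Hamiltonian depends on the \emph{value} of the density, as in models of congestion. Cardaliaguet \cite{Car} treats the convergence problem for a separable local coupling through master equations with regularized couplings. The work closest to ours is that of Ambrose and M\'esz\'aros \cite{AmbMes}. It concerns general smooth local Hamiltonians, short time horizons, and densities in a ball of $H^s(\T^d)$ with
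\[
s>\max\{\lceil(d+5)/2\rceil+1,\ 4\lceil d/2\rceil+1\}.
\]
Its authors ask whether the result becomes global in time under Lions' monotonicity condition for non-separable Hamiltonians, which is (1.6) in \cite{AchPor}.

\medskip

In this paper we answer that question. The equation is
\begin{equation}\label{eq:master}
\left\{
\begin{aligned}
&-\partial_tU-\Delta U+\cH(t,x,\nabla U,m(x))\\
&\qquad-\dm U(t,x,m)\Big[\Delta m+\diver\big(m\,D_p\cH(t,\cdot,\nabla U(t,\cdot,m),m)\big)\Big]=0,\\
&U(T,x,m)=G(m)(x),
\end{aligned}
\right.
\end{equation}
where $\dm U[\mu]$ is the derivative of $U$ in the direction $\mu$. Integrating the last term by parts gives the usual form with the Wasserstein gradient. We consider monotone data such that
\[
-K(1+|p|+q^r)\le\cH(t,x,p,q)\le K(1+|p|^\gamma),
\]
where $q$ stands for the density, $\gamma>1$ and $r>0$. Let $\gamma'=\gamma/(\gamma-1)$. We prove that \eqref{eq:master} is globally well posed for all such data \emph{if and only if}
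\begin{equation}\label{eq:range}
\gamma\le2\qquad\text{and}\qquad\gamma'\Big(1+\frac1r\Big)\ge d+2 .
\end{equation}
For quadratic growth the condition is $r\le2/d$, endpoint included. In particular, monotonicity alone is not enough. We also prove a short time theorem for $C^2$ Hamiltonians and H\"older densities, with a time of existence that depends on the density only through its supremum. To our knowledge, \eqref{eq:master} had not been solved globally in time for local Hamiltonians, even separable ones.

\medskip

The main estimate appears to be new also for the mean field games system. For non-separable local Hamiltonians, classical solutions were known for short time or under smallness conditions \cite{Amb,CirGiaMan,GomVos}, while Achdou and Porretta \cite{AchPor} constructed weak solutions on any horizon. For coercive separable Hamiltonians $H(x,p)-g(q)$ with $\gamma\le2$, Cirant and Goffi \cite{CirGof}, improving on \cite{GomPimSan}, obtain smooth solutions when $r<\gamma'/d$. If $g$ is increasing and comparable to $q^r$, $H$ is uniformly convex in a suitable sense, and its $x$-derivatives grow no faster than $H$, they reach $r<\frac{d}{d-2}\frac{\gamma'}{d+2-\gamma'}$. This goes beyond \eqref{eq:range}. Our estimate uses no separability, no coercivity and no bound on derivatives in $(t,x)$, and \eqref{eq:range} is sharp in that class. The $(t,x)$-derivatives of the Hamiltonians in our counterexamples grow faster than the Hamiltonians themselves. So we do not settle the question, raised in \cite{CirGof}, of whether any restriction on $r$ is needed for models such as $H(p)-q^r$.

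\medskip

We build $U$ from the characteristics and their linearization, following \cite{CarDelLasLio,AmbMes}. The use of the Fredholm alternative and the implicit function theorem is close to the theory of stable solutions in \cite{BriCar,BerLeySil,Ber}. The a priori estimate combines an absorption argument like that of \cite{AchPor}, a Fokker--Planck estimate from \cite{CirTon,CirGof}, and the interpolation method of \cite{AmaCra,CirGof}. At the quadratic endpoint we use integrals of the form $\int m^k\phi(u)$. Such weights imitate the Hopf--Cole transform used in \cite{CarLasLioPor} and we do not claim them as new; the point here is to choose $k$ in terms of $\sup u$. In the counterexamples we choose a singular solution first and the coefficients afterwards, in the spirit of De Giorgi \cite{DeG}.

\medskip

Section \ref{sec:prelim} contains the assumptions, the main theorems and the plan of the proofs. Section \ref{sec:lin} treats the characteristics and the linearized system, and Section \ref{sec:master} the master equation. The global estimate is proved in Section \ref{sec:global} and the counterexamples are constructed in Section \ref{sec:sharp}. Appendix \ref{sec:app} records a local estimate for equations with quadratic growth.

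\section{Preliminaries, assumptions and main theorems}\label{sec:prelim}

Let $\T^d=\R^d/\Z^d$, $T>0$, $\la p\ra=(1+|p|^2)^{1/2}$ and $P_t=e^{t\Delta}$. We write $C^0$, $C^1$, $C^\alpha$ for spaces of functions on $\T^d$, and $m_t$ for $m(t,\cdot)$. The set $\sQ$ of continuous probability densities carries the topology of $C^0$, and $\sQ_R:=\{m\in\sQ:\|m\|_\infty\le R\}$.

\medskip

{\bf Standing assumptions.} We always assume
\begin{equation}\label{H1}\tag{H1}
\cH\in C^2([0,T]\times\T^d\times\R^d\times\R),
\end{equation}
\begin{equation}\label{H2}\tag{H2}
G:C^0\to C^1\ \text{ is of class $C^1$, and $G$, $G'$ are bounded on bounded sets.}
\end{equation}
Only the values of $\cH$ for $q\ge0$ matter. At each point $(t,x,p,q)$ we define a quadratic form in $(\xi,\mu)\in\R^d\times\R$ by
\[
\cB(\xi,\mu):=-\partial_q\cH\,\mu^2+q\mu\,D_p\partial_q\cH\cdot\xi+q\,D^2_{pp}\cH\,\xi\cdot\xi .
\]
The monotonicity condition is
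\begin{equation}\label{H3}\tag{H3}
\cB\ge0\ \text{ for } q\ge0,\qquad\int_{\T^d}(G(m)-G(\tilde m))(m-\tilde m)\ge0\ \text{ for } m,\tilde m\in\sQ .
\end{equation}
It need not be strict, and it implies that $\cH$ is convex in $p$. The growth condition is that, for some $K>0$ and all $q\ge0$ and $m\in\sQ$,
\begin{equation}\label{H4}\tag{H4}
-K(1+|p|+q^r)\le\cH(t,x,p,q)\le K(1+|p|^\gamma),\qquad\|G(m)\|_{C^1}\le K .
\end{equation}

\begin{remark}
Conditions \eqref{H1}, \eqref{H3} and \eqref{H4} hold for the congestion Hamiltonians
\[
\cH=\frac{a(t,x)\la p\ra^\gamma}{(1+q)^{\sigma}}+e(t,x)\cdot p-f(t,x,q),\qquad0\le\sigma\le4/\gamma',
\]
if $a\ge0$, $e$, $f$ are of class $C^2$, $\partial_qf\ge0$ and $f\le C(1+q^r)$. An admissible final cost is $G(m)=W*g(W*m)$, with $W$ smooth and even and $g\in C^1$ non-decreasing. Condition \eqref{H2} asks for a gain of one derivative, as \cite{AmbMes} does in the Sobolev scale. It covers their model cost $W*g(m)$.
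\end{remark}

The characteristics of \eqref{eq:master} solve
\begin{equation}\label{eq:mfg}
\left\{
\begin{aligned}
&-\partial_tu-\Delta u+\cH(t,x,\nabla u,m)=0&&\text{in }(t_0,T)\times\T^d,\\
&\partial_tm-\Delta m-\diver(mD_p\cH(t,x,\nabla u,m))=0&&\text{in }(t_0,T)\times\T^d,\\
&m_{t_0}=m_0\in\sQ,\qquad u_T=G(m_T).
\end{aligned}
\right.
\end{equation}
By a \emph{solution} of \eqref{eq:mfg}, or of a linear system of the same type, we mean a pair in $C([t_0,T];C^1)\times C([t_0,T];C^0)$ that satisfies the equations in the sense of distributions. Equivalently, it satisfies Duhamel's formulas.

\subsection{The derivative in the measure and the notion of solution}

For $\alpha\in(0,1)$, let $C^{\alpha-2}$ be the space of distributions $\mu$ for which the norm $\sup_{0<t\le1}t^{1-\alpha/2}\|P_t\mu\|_\infty$ is finite. The operators $\Delta:C^\alpha\to C^{\alpha-2}$ and $\nabla:C^0\to C^{\alpha-2}$ are bounded.

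\begin{definition}\label{def:sol}
Let $\cO\subset[0,T]\times\sQ$ be relatively open and $\cO':=\cO\cap\{t<T\}$. A map $U:\cO\to C^1$, written $U(t,x,m)=U(t,m)(x)$, is a \emph{classical solution} of \eqref{eq:master} on $\cO$ if the following hold.
\begin{itemize}
\item[(i)] $U$ is continuous and locally Lipschitz with respect to $m$, and $U(T,m)=G(m)$.
\item[(ii)] $\partial_tU:\cO'\to C^0$ exists and is continuous. There are linear maps $\dm U(t,m):\bigcup_\alpha C^{\alpha-2}\to C^0$, bounded on each $C^{\alpha-2}$ and continuous in $(t,m)\in\cO'$ for the corresponding operator norm, such that
\[
\frac{d}{d\e}\Big|_{\e=0^+}U(t,m+\e(\tilde m-m))=\dm U(t,m)[\tilde m-m]\qquad\text{for all }\tilde m\in\sQ.
\]
\item[(iii)] If $(t,m)\in\cO'$ and $m$ is H\"older continuous, then $U(t,m)\in C^2$ and \eqref{eq:master} holds at every $x\in\T^d$.
\end{itemize}
\end{definition}

\begin{remark}
For $\cH=-q$ and $G=0$ one finds $U(t,m)=\int_0^{T-t}P_{2s}m\,ds$, so that $2\Delta U=P_{2(T-t)}m-m$. When $d\ge2$, H\"older continuity in (iii) therefore cannot be replaced by continuity. Moreover, the kernel of $\dm U$ has Fourier coefficients of size $|k|^{-2}$, and it belongs to $H^s$ only for $s<2-d/2$. The definition of solution in the arXiv version of \cite{AmbMes} asks for a kernel in $H^s$ with $s$ large, which read literally fails in this example. This is why we treat $\dm U$ as an operator.
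\end{remark}

We can now state our results.

\begin{theorem}[Short time]\label{thm:short}
Assume \eqref{H1}--\eqref{H2}. There is a relatively open set $\cD\subset[0,T]\times\sQ$ on which \eqref{eq:master} has exactly one classical solution. For each $R$ there is $\tau_R>0$, depending only on $d$, $R$ and local bounds for the data, such that $\cD$ contains every $(t,m)$ with $m\in\sQ_R$ and $T-t\le\tau_R$.
\end{theorem}

\begin{theorem}[Monotone data]\label{thm:mono}
Assume \eqref{H1}--\eqref{H3}. Then \eqref{eq:mfg} has at most one solution. The set $\cD$ of pairs $(t_0,m_0)$ for which it has one is relatively open and contains $\{T\}\times\sQ$, and \eqref{eq:master} has exactly one classical solution on $\cD$. If a sequence in $\cD$ converges to a point outside $\cD$, then $\|\nabla u\|_\infty+\|m\|_\infty\to\infty$ along it.
\end{theorem}

\begin{theorem}[Global well-posedness]\label{thm:global}
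Assume \eqref{H1}--\eqref{H4} with $(\gamma,r)$ satisfying \eqref{eq:range}. Then \eqref{eq:mfg} has a unique solution for every $(t_0,m_0)$, and \eqref{eq:master} has a unique classical solution on $[0,T]\times\sQ$. No restriction on $T$ is needed.
\end{theorem}

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $d\ge1$ and $T>0$, and suppose that $\gamma>1$ and $r>0$ violate \eqref{eq:range}. There are $C^\infty$ data $\cH$, $G$ satisfying \eqref{H1}--\eqref{H4} for which \eqref{eq:master} has no classical solution on $[0,T]\times\sQ$.

If $\gamma\le2$, we can arrange that $\cB$ is positive definite for $q>0$, that $\cH\ge\frac12|p|^\gamma-C(1+q^r)$, and that there is no classical solution on $[t,T]\times\sQ$ for any $t<T$. For the same $\cH$ and an affine monotone final cost, \eqref{eq:mfg} has no solution from a certain smooth positive $m_0$.
\end{theorem}

\subsection{The strategy of the proofs}

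The candidate solution is
\begin{equation}\label{eq:U}
U(t_0,m_0):=u(t_0,\cdot),\qquad\text{where $(u,m)$ solves \eqref{eq:mfg}}.
\end{equation}

{\bf Step 1.} We write \eqref{eq:mfg} as a fixed point problem in a space of continuous functions. Its derivative is invertible if the horizon is short or the data are monotone.

{\bf Step 2.} A perturbation of $m_0$ in $C^{\alpha-2}$ creates only an integrable singularity in time. Hence $\dm U$ extends to $C^{\alpha-2}$, which is what the master equation requires.

{\bf Step 3.} Under \eqref{eq:range} we bound $\nabla u$ and $m$ a priori, and conclude by continuation in $t_0$.

{\bf Step 4.} If $\gamma\le2$ and \eqref{eq:range} fails, we construct a characteristic whose density blows up. This does not yet exclude a solution of \eqref{eq:master}, since characteristics might simply leave $\sQ$. We exclude it by perturbing $G$ so that $\dm U$ becomes discontinuous. If $\gamma>2$, we make $\nabla U$ blow up.

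\subsection{Some standard parabolic estimates}

Below, $\|\cdot\|_a$ is the norm of $L^a((t_0,T)\times\T^d)$. We use the following facts; see \cite{LSU,Aro,AroSer}.

\smallskip

(E1) For $j\ge0$, $\|(t\Delta)^jP_tf\|_\infty+\sqrt t\,\|(t\Delta)^j\nabla P_tf\|_\infty\le C_j\|f\|_\infty$. The operator $f\mapsto\int_{t_0}^t\nabla P_{t-t'}f(t')\,dt'$ maps $L^\infty$ boundedly into a H\"older space in $(t,x)$. It maps $L^a$ to $L^\infty$ if $a>d+2$, and to $L^{a^*}$ if $1<a<d+2$ and $\frac1{a^*}=\frac1a-\frac1{d+2}$.

\smallskip

(E2) Let $w\in C([t_0,T];C^1)$, with $\partial_tw+\Delta w$ bounded and $w_T\le0$. Suppose that $-\partial_tw-\Delta w\le\Lambda|\nabla w|+f$ with $f\ge0$. Aronson's Gaussian bound gives
\[
w\le C\,\cI f,\qquad\cI f(t):=\int_t^TP_{C(t'-t)}f(t')\,dt',\qquad C=C(d,T,\Lambda).
\]
If $f$ is constant, then $w\le fT$ for any $\Lambda$. The operator $\cI$ maps $L^a$ to $L^\infty$ if $a>\frac{d+2}2$, and to $L^{a^*}$ if $1<a<\frac{d+2}2$ and $\frac1{a^*}=\frac1a-\frac2{d+2}$.

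\smallskip

(E3) If $w_T=0$ and $1<a<\infty$, then $\|w\|_{W^{2,1}_a}\le C\|\partial_tw+\Delta w\|_a$.

\smallskip

(E4) For bounded $b$, the equation $\partial_tm-\Delta m-\diver(mb)=0$ is uniquely solvable in $C([t_0,T];C^0)$ and preserves $\sQ$. Its solutions belong to $L^2_tH^1_x$, and $\|m\|_\infty\le C(d,T,\|b\|_\infty)\|m_0\|_\infty$. Non-negative solutions satisfy the parabolic Harnack inequality on cylinders of radius $\varrho$, with a constant depending only on $d$ and on a bound for $\varrho|b|$ in the cylinder. In particular $m_t>0$ for $t>t_0$ if $m_0\in\sQ$.

\smallskip

Finally, let $v\in C([t_0,T];C^1)$ and $\mu\in C([t_0,T];C^0)$ satisfy $-\partial_tv-\Delta v=f$ and $\partial_t\mu-\Delta\mu=\diver J$, with $f$ and $J$ continuous. Mollifying in $x$ gives
\begin{equation}\label{eq:dual}
\int v_{t_0}\mu_{t_0}=\int v_T\mu_T+\iint(f\mu+J\cdot\nabla v).
\end{equation}

\section{Well-posedness of the characteristics and of the linearized system}\label{sec:lin}

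The linearization of \eqref{eq:mfg} at a solution $(u,m)$ is
\begin{equation}\label{eq:lin}
\left\{
\begin{aligned}
&-\partial_tv-\Delta v+D_p\cH\cdot\nabla v+\partial_q\cH\,\mu=0,\\
&\partial_t\mu-\Delta\mu-\diver\big[\mu D_p\cH+mD^2_{pp}\cH\nabla v+m\mu D_p\partial_q\cH\big]=0,\\
&\mu_{t_0}=\mu_0,\qquad v_T=G'(m_T)\mu_T,
\end{aligned}
\right.
\end{equation}
with coefficients evaluated at $(t,x,\nabla u,m)$. By \eqref{eq:dual},
\begin{equation}\label{eq:energy}
\int v_{t_0}\mu_0=\int v_T\mu_T+\iint\cB(\nabla v,\mu).
\end{equation}
The difference $(v,\mu)$ of two solutions of \eqref{eq:mfg} satisfies the same two equations, with $D_p\cH$, $\partial_q\cH$, $qD^2_{pp}\cH$ and $qD_p\partial_q\cH$ replaced by their averages over the segment joining the two solutions. So \eqref{eq:energy} holds for it too, with the averaged form. The next lemma is Lions' uniqueness argument, arranged so that strictness is not needed.

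\begin{lemma}\label{lem:unique}
Under \eqref{H3}, the system \eqref{eq:mfg} has at most one solution, and \eqref{eq:lin} with $\mu_0=0$ has only the zero solution.
\end{lemma}

\begin{proof}
In both cases $\int v_T\mu_T\ge0$. In the linear case this follows by differentiating the inequality for $G$ at $m_T>0$ in the direction $\mu_T$, which has mean zero. By \eqref{eq:energy}, $\cB(\nabla v,\mu)$ vanishes identically. Since $\cB\ge0$, so does its derivative in $\xi$:
\[
2mD^2_{pp}\cH\nabla v+m\mu D_p\partial_q\cH=0
\]
(with averaged coefficients in the nonlinear case). Hence $\mu$ solves a Fokker--Planck equation with the bounded drift $D_p\cH+\frac m2D_p\partial_q\cH$ and zero initial datum. Thus $\mu=0$. Then $v_T=0$, and $v=0$.
\end{proof}

To work in a fixed space, let $\tau=T-t_0$ and $t=t_0+\tau\sigma$ with $\sigma\in[0,1]$. Let $X:=C([0,1]\times\T^d;\R^d\times\R)$ with the supremum norm, and set
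\[
\cA_\tau J(\sigma):=\tau\int_0^\sigma\diver P_{\tau(\sigma-\sigma')}J(\sigma')\,d\sigma',\qquad
\cE_\tau f(\sigma):=\tau\int_\sigma^1P_{\tau(\sigma'-\sigma)}f(\sigma')\,d\sigma'.
\]
For $m_0\in C^0$ and $z=(w,m)\in X$, define $\Phi(t_0,m_0,z):=(\nabla\hat u,\hat m)$ by
\begin{equation}\label{eq:Phi}
\hat m=P_{\tau\sigma}m_0+\cA_\tau[mD_p\cH(t,x,z)],\qquad
\hat u=P_{\tau(1-\sigma)}G(\hat m(1))-\cE_\tau[\cH(t,x,z)].
\end{equation}
The fixed points of $\Phi$ are the pairs $z=(\nabla u,m)$ with $(u,m)$ a solution of \eqref{eq:mfg}.

By (E1), the operators $\cA_\tau$ and $\nabla\cE_\tau$ have norm at most $C\sqrt\tau$. They send the unit ball into one compact set for all $\tau\le T$. For $\tau>0$ they are of class $C^1$ in $\tau$ for the operator norm, and so is $f\mapsto(P_{\tau\sigma}f)_{\sigma\in[0,1]}$. With \eqref{H1} and \eqref{H2} this gives the following properties.
\begin{itemize}
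\item[(a)] $\Phi$ and $\cT:=D_z\Phi$ are continuous on $[0,T]\times C^0\times X$. The map $\Phi$ is locally Lipschitz in $m_0$, and of class $C^1$ on $\{t_0<T\}$.
\item[(b)] $\cT$ is compact. If $\|m_0\|_\infty,\|z\|\le N$, then $\|\cT\|\le C_N\sqrt\tau$, with $C_N\ge1$ non-decreasing in $N$.
\item[(c)] If $(t_k,m_0^k)$ converges and $z_k$ is bounded, then $\Phi(t_k,m_0^k,z_k)$ has a convergent subsequence.
\end{itemize}

We call a solution \emph{short} if $\|z\|<N$ and $T-t_0<(2C_N)^{-2}$ for some $N$. In the setting of Theorem \ref{thm:short} we call the short solutions \emph{admissible}. In the setting of Theorem \ref{thm:mono} all solutions are admissible. In both cases the restriction of an admissible solution to a later initial time is admissible. Let $\cD\subset[0,T]\times\sQ$ be the set of data that have an admissible solution.

\begin{proposition}\label{prop:ift}
Each point of $\cD$ has exactly one admissible solution $z$, and $I-\cT$ is invertible at $z$. The set $\cD$ is relatively open and contains all $(t_0,m_0)$ with $m_0\in\sQ_R$ and $T-t_0\le\tau_R$. Near each point of $\cD$, the map $(t_0,m_0)\mapsto z$ extends to a neighborhood in $[0,T]\times C^0$, on which it is continuous, locally Lipschitz in $m_0$, and of class $C^1$ for $t_0<T$.
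\end{proposition}

\begin{proof}
Two short solutions with the same data both satisfy the definition with the larger of their two values of $N$. On the ball of that radius $\|\cT\|\le\frac12$. So they coincide, and $I-\cT$ is invertible. Under \eqref{H3}, uniqueness is Lemma \ref{lem:unique}. The kernel of $I-\cT$ consists of the pairs $(\nabla v,\mu)$ solving \eqref{eq:lin} with $\mu_0=0$, so it is trivial, and the Fredholm alternative applies.

The implicit function theorem now gives the local extension. It also shows that $\cD$ is open, because being short is an open condition.

Finally, let $m_0\in\sQ_R$ and $N:=R+3+\sup\{\|G(n)\|_{C^1}:\|n\|_\infty\le R+1\}$. For small $\tau$, the map $\Phi(t_0,m_0,\cdot)$ is a contraction of the closed ball of radius $N-1$ into itself, and its fixed point is short.
\end{proof}

\section{The first variation and well-posedness of the master equation}\label{sec:master}

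\begin{proposition}\label{prop:U}
The function $U$ defined on $\cD$ by \eqref{eq:U} satisfies (i) and (ii) of Definition \ref{def:sol}. For $\mu_0\in C^0$ we have $\dm U(t_0,m_0)[\mu_0]=v_{t_0}$, where $(v,\mu)$ solves \eqref{eq:lin}.
\end{proposition}

\begin{proof}
We have $U=\hat u(0)$ in \eqref{eq:Phi}. So Proposition \ref{prop:ift} gives (i) and shows that $U$ is of class $C^1$ for $t_0<T$. The derivative of $z$ in the direction $\mu_0\in C^0$ is
\[
(\xi,\mu)=(I-\cT)^{-1}\big(P_{\tau(1-\sigma)}\nabla G'(m_T)P_\tau\mu_0,\ P_{\tau\sigma}\mu_0\big),
\]
which is the solution $(\nabla v,\mu)$ of \eqref{eq:lin}. Moreover
\begin{equation}\label{eq:dU}
\dm U[\mu_0]=P_\tau G'(m_T)\mu(1)-\cE_\tau[D_p\cH\cdot\xi+\partial_q\cH\,\mu](0).
\end{equation}

It remains to extend these formulas to $\mu_0\in C^{\alpha-2}$. Let $\nu=1-\alpha/2\in(\frac12,1)$, and let $X_\nu$ be the space of continuous maps on $(0,1]\times\T^d$ with $\sup\sigma^\nu|z|<\infty$. For $\tau>0$, the pair to which $(I-\cT)^{-1}$ is applied is a bounded linear function of $\mu_0\in C^{\alpha-2}$ with values in $X_\nu$. We have
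\[
\int_0^1|\sigma-\sigma'|^{-1/2}(\sigma')^{-\nu}d\sigma'\le C\sigma^{1/2-\nu},\qquad
\int_0^1|\sigma-\sigma'|^{-1/2}(\sigma')^{1/2-\nu}d\sigma'\le C .
\]
Hence $\cT$ is bounded from $X_\nu$ to $X_{\nu-1/2}$ and from $X_{\nu-1/2}$ to $X$. The operator
\[
I+\cT+(I-\cT)^{-1}\cT^2
\]
is therefore a bounded extension of $(I-\cT)^{-1}$ to $X_\nu$. Since $\nu<1$, the right-hand side of \eqref{eq:dU} is bounded from $X_\nu$ to $C^0$. By (E1) and Proposition \ref{prop:ift}, all these operators are norm continuous in $(t_0,m_0)$ for $t_0<T$. The formulas do not depend on $\alpha$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $V$ satisfy (i) and (ii) of Definition \ref{def:sol} on $\cO$. Let $m\in C([t_1,t_2];\sQ)$ solve $\partial_tm=\Delta m+\diver J$, with $J$ continuous, $m_{t_1}$ H\"older continuous and $(t,m_t)\in\cO'$. Then $t\mapsto V(t,m_t)\in C^0$ is of class $C^1$, and
\[
\frac d{dt}V(t,m_t)=\partial_tV(t,m_t)+\dm V(t,m_t)[\Delta m_t+\diver J_t].
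\]
\end{lemma}

\begin{proof}
By Duhamel's formula, $m\in C([t_1,t_2];C^\alpha)$ for some $\alpha>0$. Hence $m\in C^1([t_1,t_2];C^{\alpha-2})$. For small $h$,
\[
V(t+h,m_{t+h})-V(t+h,m_t)=\int_0^1\dm V\big(t+h,m_t+\lambda(m_{t+h}-m_t)\big)[m_{t+h}-m_t]\,d\lambda .
\]
Divide by $h$ and use the continuity of $\dm V$ and $\partial_tV$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:short} and \ref{thm:mono}]
{\bf Existence.} Let $(t_0,m_0)\in\cD$, with $t_0<T$ and $m_0$ H\"older continuous. By Duhamel's formulas, $m$ and $\nabla u$ are H\"older continuous in $x$, locally uniformly in $t\in[t_0,T)$. So is $\cH(t,x,\nabla u,m)$. Hence $D^2u$ and $\partial_tu$ are continuous on $[t_0,T)\times\T^d$. By uniqueness of admissible solutions, $u_t=U(t,m_t)$. Differentiating this identity at $t=t_0$ with Lemma \ref{lem:chain}, and using the equation for $u$, gives \eqref{eq:master} at $(t_0,m_0)$.

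\smallskip

{\bf Uniqueness.} Let $V$ be a classical solution on $\cD$, and let $(u,m)$ be the admissible solution from $(t_0,m_0)\in\cD$ with $t_0<T$. Then $m_t$ is H\"older continuous for $t>t_0$.

We first work near $T$. For $n\in C([t_1,T];\sQ)$ close to $m_T$, let $\hat n$ solve the Fokker--Planck equation with drift $D_p\cH(t,x,\nabla V(t,n_t),n_t)$ and datum $\hat n_{t_1}=m_{t_1}$. By (i), (E1) and (E4), the map $n\mapsto\hat n$ is a contraction of a fixed small closed ball around $m_T$ into itself, once $T-t_1$ is small. Let $n$ be its fixed point. By Lemma \ref{lem:chain} and \eqref{eq:master}, the pair $(V(t,n_t),n_t)$ solves \eqref{eq:mfg} from $(t_1,m_{t_1})$. Its norm is bounded independently of $t_1$, and so is that of $(u,m)$. For $t_1$ close to $T$ both solutions are short, so they coincide. Thus $V(t_1,m_{t_1})=u_{t_1}$.

Now let $e_t:=V(t,m_t)-u_t$ for $t\in(t_0,t_1]$. Lemma \ref{lem:chain} and the two equations give
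\[
\partial_te+\Delta e=\cH(\nabla V,m)-\cH(\nabla u,m)+\dm V\Big[\diver\big(mD_p\cH(\nabla u,m)-mD_p\cH(\nabla V,m)\big)\Big].
\]
The right-hand side is bounded by $C\|\nabla e_t\|_\infty$. Since $e_{t_1}=0$,
\[
\|e_t\|_{C^1}\le C\int_t^{t_1}(t'-t)^{-1/2}\|e_{t'}\|_{C^1}\,dt'.
\]
Hence $e=0$, and by continuity $V(t_0,m_0)=U(t_0,m_0)$.

\smallskip

The last assertion of Theorem \ref{thm:mono} follows from (c): a bounded sequence of fixed points has a subsequence converging to a fixed point for the limiting data.
\end{proof}

\section{Global estimates}\label{sec:global}

\begin{theorem}\label{thm:apriori}
Assume \eqref{H1}--\eqref{H4} and \eqref{eq:range}. Every solution of \eqref{eq:mfg} with $m_0\in\sQ_R$ satisfies $\|\nabla u\|_\infty+\|m\|_\infty\le C$, where $C$ depends only on $d$, $T$, $K$, $\gamma$, $r$ and $R$.
\end{theorem}

Theorem \ref{thm:global} follows at once. For fixed $m_0$, the set of $t_0$ with $(t_0,m_0)\in\cD$ contains $T$, and it is open and closed in $[0,T]$ by Theorems \ref{thm:mono} and \ref{thm:apriori}.

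\begin{proof}
Increasing $\gamma$ or $r$ weakens \eqref{H4}. So we may assume that $\gamma\le2$ and
\[
a_0:=1+\frac1r=\frac{d+2}{\gamma'} .
\]
We evaluate $\cH$ at $(t,x,\nabla u,m)$ and set
\[
b:=D_p\cH,\qquad\ell:=b\cdot\nabla u-\cH+K,\qquad F:=m^r,\qquad w:=u-P_{T-t}G(m_T).
\]
By convexity, $\ell-K=\sup_p\,(b\cdot p-\cH(t,x,p,m))$. Thus \eqref{H4} gives, for some $c=c(K,\gamma)>0$,
\begin{equation}\label{eq:b}
\ell\ge c|b|^{\gamma'},\qquad\text{and hence}\qquad|b|^{\gamma'}\le C(1+|\nabla u|^\gamma+F).
\end{equation}
By \eqref{H4} and (E2),
\begin{equation}\label{eq:ubounds}
-K(1+T)\le u\le C(1+\cI F),\qquad|\partial_tw+\Delta w|\le C(1+|\nabla w|^\gamma+F).
\end{equation}
All the norms below are finite, because $\nabla u$ and $m$ are continuous.

\medskip

{\bf Step 1: the energy.} We claim that
\begin{equation}\label{eq:E}
\iint m|b|^{\gamma'}+\int u_{t_0}m_0\le C .
\end{equation}
Fix $N\ge1$ and a point $(t,x)$. Let $\bar p$ minimize $\cH(t,x,\cdot,N)+(K+1)\la\cdot\ra$, and let $\bar\cH$ and $\bar b$ be the values of $\cH$ and $D_p\cH$ at $(\bar p,N)$. Then $|\bar b|\le K+1$, and $|\bar p|+|\bar\cH|\le C_N$ by \eqref{H4}. Integrating $\cB\ge0$ along the segment from $(\bar p,N)$ to $(\nabla u,m)$ gives
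\[
-(\cH-\bar\cH)(m-N)+(mb-N\bar b)\cdot(\nabla u-\bar p)\ge0,
\]
that is,
\[
-N\cH\le m(\ell-K)+\bar\cH(m-N)-mb\cdot\bar p-N\bar b\cdot(\nabla u-\bar p).
\]
By \eqref{eq:b}, $|b\cdot\bar p|\le\ell+C_N$. Therefore
\[
-\partial_tu-\Delta u=-\cH\le(K+1)|\nabla u|+\frac2Nm\ell+C_N(1+m).
\]
By (E2) and $m_0\le R$,
\[
\int u_{t_0}m_0\le\frac CN\iint m\ell+C_N,
\]
with $C$ independent of $N$. On the other hand, \eqref{eq:dual} gives $\iint m\ell\le\int u_{t_0}m_0+C$. Taking $N$ large proves \eqref{eq:E}.

\medskip

{\bf Step 2: integrability of the density.} Let $\frac1a=\frac1{\gamma'}+\frac1{\gamma(1+r)}$. Then $a>1$ and $\frac1a-\frac1{1+r}=\frac1{d+2}$. By (E1), H\"older's inequality and \eqref{eq:E},
\[
\|m\|_{1+r}\le C+C\|mb\|_a\le C+C\|m\|_{1+r}^{1/\gamma}.
\]
Hence $\|m\|_{1+r}\le C$, that is, $\|F\|_{a_0}\le C$. The next two steps prove
\begin{equation}\label{eq:drift}
\|b\|_{d+2}\le C .
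\end{equation}

\medskip

{\bf Step 3: the case $\gamma<2$.} Let $a_1=\gamma a_0/(2-\gamma)$, so that
\[
\frac1{a_1}=\frac1{a_0}-\frac2{d+2},\qquad\frac2{\gamma a_0}=\frac1{a_0}+\frac1{a_1}.
\]
By \eqref{eq:ubounds} and (E2), $\|w\|_{a_1}\le C$. The Gagliardo--Nirenberg inequality and (E3) give
\[
\|\nabla w\|_{\gamma a_0}^2\le C\|w\|_{a_1}\|D^2w\|_{a_0}\le C\big(1+\|\nabla w\|_{\gamma a_0}^\gamma\big).
\]
Since $\gamma<2$, we get $\|\nabla u\|_{\gamma a_0}\le C$. As $\gamma'a_0=d+2$, \eqref{eq:drift} follows from \eqref{eq:b}.

\medskip

{\bf Step 4: the case $\gamma=2$, $r=2/d$.} Here $a_0=\frac{d+2}2$, and Step 2 just fails to bound $u$. With $S_0\ge\max\{1,c\}$ to be fixed, set
\[
S:=\max\{S_0,\ \sup u+K(1+T)\},\qquad y:=\frac{u+K(1+T)}S\in[0,1],
\]
\[
\phi:=1+y-\frac{y^2}4,\qquad\e:=\frac c{4S},\qquad k:=1+\e .
\]
Then $1\le\phi\le2$ and $\frac12\le\phi':=1-\frac y2\le1$. We differentiate $\int m^k\phi$ and integrate by parts. This is legitimate on compact subintervals of $(t_0,T)$, by (E3) and (E4). The terms in $\nabla u\cdot\nabla m$ cancel, and we obtain
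\[
\frac d{dt}\int m^k\phi=\int m^k\Big[-\frac{|\nabla u|^2}{2S^2}+\frac{\phi'}S\big(\cH-kb\cdot\nabla u\big)-k\e\phi\Big(\frac{|\nabla m|^2}{m^2}+b\cdot\frac{\nabla m}m\Big)\Big].
\]
By \eqref{eq:b} and \eqref{H4},
\[
\cH-kb\cdot\nabla u=-k(\ell-K)-\e\cH\le-c|b|^2+2K+\e K(1+|\nabla u|+m^r).
\]
The last term in the bracket is at most $-\frac\e2|\nabla m|^2/m^2+2\e|b|^2$, and $2\e=\frac c{2S}$. So the terms in $|b|^2$ have a non-positive sum. Also $\frac{\e K}S|\nabla u|\le\frac{|\nabla u|^2}{2S^2}+\frac{\e^2K^2}2$. Thus
\[
\frac d{dt}\int m^k\phi+\frac\e2\int m^{k-2}|\nabla m|^2\le C\e\int m^k+\frac{K\e}S\int m^{k+r}.
\]
Since $\int m=1$ and $1\le k\le2$, the Sobolev and H\"older inequalities give
\[
\int m^{k+2/d}\le C_d\int\big(m^{k-2}|\nabla m|^2+m^k\big).
\]
(For $d\ge3$ apply Sobolev's inequality to $m^{k/2}\in H^1$, and for $d\le2$ to $m^{(k+1)/2}\in W^{1,1}$.) We fix $S_0\ge4KC_d$ and absorb $\int m^k$ by Young's inequality. This yields
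\[
\frac d{dt}\int m^k\phi+\frac\e{8C_d}\int m^{k+r}\le C\e .
\]
At time $T$ we have $\int m^k\phi\ge1$ by Jensen's inequality. At time $t_0$, \eqref{eq:E} gives
\[
\int m_0^k\phi\le R^\e\Big(1+\int m_0\,y\Big)\le R^\e\Big(1+\frac CS\Big)\le1+C\e .
\]
Integrating in time and dividing by $\e$, we find $\iint m^{k+r}\le C$, with $C$ \emph{independent of $S$}. In other words,
\[
\|F\|_a\le C\qquad\text{for }a:=1+\tfrac d2(1+\e)\le d+1 .
\]
Now $\|P_tf\|_{L^\infty}\le Ct^{-d/(2a)}\|f\|_{L^a}$ for bounded $t$, and $\frac d{2a}\cdot\frac a{a-1}=\frac1{1+\e}$. So H\"older's inequality in time gives
\[
\sup\cI F\le C\Big(\int_0^Tt^{-\frac1{1+\e}}dt\Big)^{1-\frac1a}\le CS^{\frac d{d+1}}.
\]
By \eqref{eq:ubounds}, $S\le C+CS^{d/(d+1)}$, so $S\le C$.

It follows that $u$ is bounded, and that $F$ is bounded in $L^{a_2}$ for a fixed $a_2>\frac{d+2}2$. We extend $w$ by zero for $t>T$ and apply Lemma \ref{lem:quad}. This gives $\|\nabla u\|_{2a_2}\le C$, and \eqref{eq:drift} follows from \eqref{eq:b}.

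\medskip

{\bf Step 5: conclusion.} Let $j\ge2$ and $g=m^{j/2}$. We test the equation for $m$ with $m^{j-1}$ and use $\|g\|_{L^{2(d+2)/d}}\le C\|g\|_{L^2}^{2/(d+2)}\|g\|_{H^1}^{d/(d+2)}$. We get
\[
\frac d{dt}\int g^2+\int|\nabla g|^2\le C_j\int|b|^2g^2\le\int|\nabla g|^2+C_j\Big(1+\int|b|^{d+2}\Big)\int g^2 .
\]
By \eqref{eq:drift} and Gronwall's lemma, $m$ and $F$ are bounded in every $L^j$ with $j<\infty$. Then $u$ is bounded by \eqref{eq:ubounds}, and $\nabla u$ is bounded by Lemma \ref{lem:quad} with an exponent larger than $d+2$. By \eqref{eq:b}, $mb$ is bounded in every $L^j$ with $j<\infty$. So $m$ is bounded by (E1).
\end{proof}

\section{Sharpness of the growth conditions}\label{sec:sharp}

We prove Theorem \ref{thm:sharp}. In Subsections \ref{ss:sing}--\ref{ss:master} we assume that $\gamma\le2$ and $\gamma'(1+1/r)<d+2$. With $\beta:=\gamma'/r$ and $\theta:=\gamma'-2\ge0$, this reads
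\begin{equation}\label{eq:super}
\beta+\theta<d .
\end{equation}

\subsection{A singular pair}\label{ss:sing}

Let $s=T-t$, let $|x|$ be the distance to $0$ in $\T^d$, and set $\rho:=(s+\kappa|x|^2)^{1/2}$, with $\kappa\in(0,1)$ to be fixed. Let $\zeta$ be a smooth cutoff, supported in $\{|x|<1/4\}$ and equal to $1$ near $0$. Define
\[
m^*:=1+c_0\diver(\zeta x\rho^{-\beta}),\qquad b^*:=\frac{c_0\,\zeta x\,\partial_t\rho^{-\beta}-\nabla m^*}{m^*}.
\]
We have
\[
n:=\diver(x\rho^{-\beta})=(d-\beta)\rho^{-\beta}+\beta s\rho^{-\beta-2}>0,
\]
so $m^*\ge\frac12$ if $c_0>0$ is small. Both $m^*$ and $b^*$ are smooth on $[0,T]\times\T^d$ away from $(T,0)$. Moreover $m^*$ has mass one, is comparable to $\rho^{-\beta}$, and solves $\partial_tm^*-\Delta m^*-\diver(m^*b^*)=0$.

We work near $x=0$, where $\zeta=1$. There $-\nabla n=\omega_1nx$ with $0\le\omega_1\le\kappa(\beta+2)\rho^{-2}$. Also $\partial_t\rho^{-\beta}=\frac\beta2\rho^{-\beta-2}$ and $n\rho^{\beta+2}\ge\max\{d\cdot s,\ (d-\beta)\rho^2\}$. Hence $b^*=\omega x$, where
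\begin{equation}\label{eq:omega}
0\le\omega\le\min\Big\{\frac{\omega_0}s,\ \frac C{\rho^2}\Big\},\qquad\omega_0:=\frac\beta{2d}+\kappa(\beta+2).
\end{equation}
Let $\nu:=\frac12-\omega_0$. By \eqref{eq:super} we can fix $\kappa$ so small that $\nu d>\theta/2$. Set
\[
\cL:=-\partial_t-\Delta+b^*\cdot\nabla,\qquad u_1:=s^{-\theta/2}e^{-\nu|x|^2/(2s)},\qquad u_2:=s\rho^{-\gamma'} .
\]
A computation using \eqref{eq:omega} gives
\[
\cL u_1=\frac{u_1}s\Big[\nu d-\frac\theta2+\frac{\nu|x|^2}s\Big(\frac12-\nu-s\omega\Big)\Big]\ge\Big(\nu d-\frac\theta2\Big)\frac{u_1}s,
\qquad\cL u_2\ge\rho^{-\gamma'}\Big(1-\frac{Cs}{\rho^2}\Big).
\]
Where $s\ge\rho^2/(2C)$, the function $u_1/s$ is comparable to $\rho^{-\gamma'}$. So $\cL(u_2+Bu_1)\ge\frac12\rho^{-\gamma'}$ for a large constant $B$. With $A$ to be fixed, we define
\[
u^*:=A\zeta\,(u_2+Bu_1).
\]
This function is smooth away from $(T,0)$ and vanishes at $t=T$ for $x\ne0$. Write $M:=\rho^{-\gamma'}$ and $p^*:=\nabla u^*$. In a punctured neighborhood $\mathcal N$ of $(T,0)$ we have $M\ge1$ and
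\begin{equation}\label{eq:star}
|b^*|\le C_0M^{1/\gamma'},\qquad\tfrac A2M\le\cL u^*\le C_AM,\qquad\la p^*\ra\le C_AM^{1/\gamma},
\end{equation}
with $C_0$ independent of $A$. Finally, $m^*_t\to m^*_T$ in $L^1$ as $t\to T$, and
\begin{equation}\label{eq:vanish}
\int|u^*_t|\,m^*_t\to0\qquad\text{as }t\to T .
\end{equation}
Indeed, $u_1$ contributes $O(s^{(d-\beta-\theta)/2})$, and $u_2m^*\le C|x|^{-\beta-\theta}$ is integrable by \eqref{eq:super}.

\subsection{A monotone Hamiltonian for this pair}

Let $\cH_0(p):=\la p\ra^\gamma$, so that $D^2\cH_0\ge\gamma(\gamma-1)\la p\ra^{\gamma-2}I$. For $(t,x)\in\mathcal N$ and $\eta\in(0,\frac12)$, consider the affine function of $p$
\[
E(p):=\big(b^*-\eta D\cH_0(p^*)\big)\cdot p-\cL u^*+\arctan m^*+\eta\big(p^*\cdot D\cH_0(p^*)-\cH_0(p^*)\big).
\]
At $p^*$, the function $\eta\cH_0+E$ has gradient $b^*$ and value $\partial_tu^*+\Delta u^*+\arctan m^*$. We fix $A$ large and then $\eta$ small. By \eqref{eq:star} and Young's inequality,
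\begin{equation}\label{eq:affine}
E(p)\le2C_0M^{1/\gamma'}|p|-\big(\tfrac A2-3\big)M\le(1-\eta)\cH_0(p)-M .
\end{equation}
Let $\vartheta$ be smooth and convex, with $\vartheta(y)=\max\{y,0\}$ for $|y|\ge1$. Put
\[
Z:=\Lambda+\frac{E-(1-\eta)\cH_0}M,\qquad W:=M\big(\Lambda-\vartheta(Z)\big).
\]
By \eqref{eq:star} we can fix a constant $\Lambda\ge2$ such that $Z(p^*)>1$. Then $\cH_0-W=\eta\cH_0+E$ near $p^*$. Furthermore,
\begin{equation}\label{eq:W}
\begin{gathered}
M\le W\le\Lambda M,\qquad D^2_{pp}W\le(1-\eta)D^2\cH_0,\\
|D_pW|\le CM^{1/\gamma'},\qquad|D_pW|^2\le CW\la p\ra^{\gamma-2}.
\end{gathered}
\end{equation}
The first bound holds because $Z\le\Lambda-1$, and the second because $\vartheta''\ge0$ and $0\le\vartheta'\le1$. For the last two, note that $D_pW=0$ unless $Z\ge-1$. In that case \eqref{eq:affine} gives $\la p\ra\le CM^{1/\gamma}$, and we use $2/\gamma'=1+(\gamma-2)/\gamma$.

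Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Let $\tilde\zeta(t,x)\in[0,1]$ be a cutoff supported in $\mathcal N\cup\{(T,0)\}$ and equal to $1$ near $(T,0)$. Define
\[
\cH^\sharp:=\cH_0(p)-\arctan q-\tilde\zeta\,\chi\Big(\e\log\frac q{m^*}\Big)W .
\]
The last term is set to zero for $q\le0$ and at $(T,0)$. For bounded $q$ it vanishes near $(T,0)$, because $m^*\to\infty$ there. So $\cH^\sharp$ is of class $C^\infty$. By \eqref{eq:W}, if $\e>0$ is small, its quadratic form satisfies
\begin{equation}\label{eq:strict}
\begin{aligned}
\cB(\xi,\mu)&\ge\frac{\mu^2}{1+q^2}+\e\tilde\zeta\chi'\Big(\frac{W\mu^2}q-\mu D_pW\cdot\xi\Big)+\eta qD^2\cH_0\,\xi\cdot\xi\\
&\ge\frac{\mu^2}{1+q^2}+\frac\eta2qD^2\cH_0\,\xi\cdot\xi .
\end{aligned}
\end{equation}
Here we used that the bracket is at least $-q|D_pW\cdot\xi|^2/(4W)$.

Near $(T,0)$, at the point $(p^*,m^*)$, we have $D_p\cH^\sharp=b^*$ and $\cH^\sharp=\partial_tu^*+\Delta u^*$. So there are smooth functions $e$ and $f$, vanishing near $(T,0)$, such that
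\[
\cH:=\cH^\sharp+e(t,x)\cdot p+f(t,x)
\]
satisfies these two identities everywhere. Thus $(u^*,m^*)$ solves both equations of \eqref{eq:mfg} for $t<T$, and \eqref{eq:strict} holds for $\cH$. On the support of the term containing $W$ we have $q\ge e^{-1/\e}m^*$, and hence $M=\rho^{-\beta r}\le Cq^r$. Therefore, for $q\ge0$,
\begin{equation}\label{eq:Hbounds}
\tfrac12\la p\ra^\gamma-C\big(1+\min\{q^r,\rho^{-\gamma'}\}\big)\le\cH\le C\la p\ra^\gamma,\qquad|D_p\cH|\le C\big(\la p\ra^{\gamma-1}+\rho^{-1}\big).
\end{equation}

\subsection{Blow-up of the characteristics}

Let $\psi$ be smooth, even, supported in $\{|x|<1/20\}$, and without vanishing Fourier coefficients. All but countably many small dilations of an even bump function have the last property, since its Fourier transform is analytic and non-zero at the origin. Set
\[
\Gamma\mu:=\psi*\mu,\qquad G_0(m):=\Gamma^2(m-m_T^*).
\]
The data $(\cH,G_0)$ satisfy \eqref{H1}--\eqref{H4}.

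\begin{lemma}\label{lem:nosol}
For the data $(\cH,G_0)$, the system \eqref{eq:mfg} has no solution from $(0,m^*_0)$.
\end{lemma}

\begin{proof}
Let $(u,m)$ be a solution. For $t<T$, we apply \eqref{eq:energy} to the difference of the two solutions on $[0,t]$. With \eqref{eq:strict} this gives
\[
\int(u^*_t-u_t)(m^*_t-m_t)+\int_0^t\!\!\int\frac{(m^*-m)^2}{1+\max\{m^*,m\}^2}\le0 .
\]
By \eqref{eq:vanish}, the first term tends to $\|\Gamma(m_T-m^*_T)\|_{L^2}^2\ge0$ as $t\to T$. So $m=m^*$, which is impossible because $m$ is bounded.
\end{proof}

Let $t_*<T$ be the largest time with $(t_*,m^*_0)\notin\cD$. Take $t_k\downarrow t_*$, and let $(u^k,m^k)$ be the solution from $(t_k,m_0^*)$. By Theorem \ref{thm:mono},
\begin{equation}\label{eq:blow}
\|\nabla u^k\|_\infty+\|m^k\|_\infty\to\infty .
\end{equation}

\begin{lemma}\label{lem:seq}
We have $\|m^k_T\|_\infty\to\infty$. The sequence $(m^k)$ is precompact for locally uniform convergence on $(t_*,T)\times\T^d$. If $\Omega\subset\T^d\setminus\{0\}$ is compact and $t'\in(t_*,T)$, then $|\nabla u^k|+m^k+1/m^k\le C$ on $[t',T]\times\Omega$ for large $k$.
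\end{lemma}

\begin{proof}
First, $\cI(\rho^{-\gamma'})\le C\rho^{2-\gamma'}$. To see this, fix a point at which $\rho=\rho_0$. The time interval of integration has length at most $\rho_0^2$, which controls the region $\{\rho\ge c\rho_0\}$. For small $c$, on $\{\rho\le c\rho_0\}$ the kernel is at most $C\rho_0^{-d}$, and $\rho^{-\gamma'}$ has integral $O(\rho_0^{d+2-\gamma'})$ because $\gamma'<d+2$.

By (E2) and \eqref{eq:Hbounds}, it follows that $|u^k|\le C\rho^{2-\gamma'}$. Let $w^k:=u^k-P_{T-t}u^k_T$, extended by zero for $t>T$. Around a point at which $\rho=\rho_0$, we rescale $\rho_0^{\gamma'-2}w^k$ from a cylinder of radius $c\rho_0$ to the unit cylinder. The rescaled function $\tilde w$ is bounded and satisfies $|\partial_t\tilde w+\Delta\tilde w|\le C(1+|\nabla\tilde w|^\gamma)$. Lemma \ref{lem:quad} and \eqref{eq:Hbounds} give
\[
|\nabla u^k|\le C\rho^{1-\gamma'},\qquad|D_p\cH(t,x,\nabla u^k,m^k)|\le C/\rho .
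\]
Thus the drifts are uniformly bounded on $[t_k,t']\times\T^d$ for each $t'<T$. By (E4) and (E1), the densities $m^k$ are uniformly bounded there, and the precompactness follows.

Extend $m^k$ beyond $T$ by the heat equation. A point $(t,x)\neq(T,0)$ with $t'\le t\le T$ and $\rho(t,x)=\rho_0$ can be joined to a point at time $T+\rho_0^2$ by a Harnack chain. The chain has boundedly many cylinders of radius comparable to $\rho_0$, all at parabolic distance at least $c\rho_0$ from $(T,0)$. On these cylinders the drift is at most $C/\rho_0$. Hence
\[
m^k(t,x)\le C\|P_{\rho_0^2}m^k_T\|_\infty\le C\min\{\|m_T^k\|_\infty,\ \rho_0^{-d}\}.
\]
For the lower bound on $[t',T]\times\Omega$, use a Harnack chain starting from a point at time $(t_*+t')/2$ at which $m^k\ge1$.

Finally, suppose that $\|m^k_T\|_\infty$ is bounded along a subsequence. Then so is $\|m^k\|_\infty$. By \eqref{eq:Hbounds}, (E2) and Lemma \ref{lem:quad}, so is $\|\nabla u^k\|_\infty$. This contradicts \eqref{eq:blow}.
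\end{proof}

\subsection{Non-existence for the master equation}\label{ss:master}

We now change the final cost so that its values at the points $m^k_T$ stay the same, while its derivatives there oscillate.

Passing to a subsequence, we may assume that $\|m^k_T\|_\infty$ is strictly increasing, that $m^k$ converges locally uniformly on $(t_*,T)\times\T^d$, and that $y_k:=\Gamma m^k_T$ converges in $L^2$. The $y_k$ are distinct because $\Gamma$ is injective. After discarding at most one of them, none equals the limit. The set
\[
\mathcal K_k:=\{\Gamma n:\ n\in L^\infty,\ \|n\|_\infty\le\|m^k_T\|_\infty-1\}
\]
is compact in $L^2$ and does not contain $y_k$. So there are $\delta_k\in(0,1)$ such that the closed balls $\bar B(y_k,\delta_k)\subset L^2$ are pairwise disjoint and $\bar B(y_k,\delta_k)\cap\mathcal K_k=\emptyset$. Let $\varpi$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Define
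\[
G(m):=G_0(m)+\e_0\sum_{k\text{ even}}\varpi\Big(\frac{\|\Gamma m-y_k\|_{L^2}^2}{\delta_k^2}\Big)\,\Gamma(\Gamma m-y_k).
\]
On a bounded subset of $C^0$ only finitely many terms are non-zero, so $G$ is of class $C^\infty$. At each $m$ at most one term is non-zero. Hence $G'(m)=\Gamma(I+\e_0\Theta(m))\Gamma$, where $\Theta(m)$ is bounded on $L^2$ by a constant depending only on $\varpi$. For small $\e_0>0$, the data $(\cH,G)$ therefore satisfy \eqref{H1}--\eqref{H4}. Moreover
\[
G(m^k_T)=G_0(m^k_T),\qquad G'(m^k_T)=\lambda_k\Gamma^2,\qquad
\lambda_k=\begin{cases}1+\e_0,&k\text{ even},\\1,&k\text{ odd}.\end{cases}
\]
In particular, $(u^k,m^k)$ also solves \eqref{eq:mfg} for the cost $G$. From now on $U$ and $\cD$ refer to $(\cH,G)$.

Fix a smooth function $\mu_0\ne0$ of mean zero, such that $\mu_0$ and $\Gamma^2\mu_0$ are supported in a compact set $\Omega$ that does not contain $0$. We claim that, uniformly for large $k$ and $t$ close to $T$,
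\begin{equation}\label{eq:osc}
\int\mu_0\,\dm U(t,m^k_t)[\mu_0]=\lambda_k\|\Gamma\mu_0\|_{L^2}^2+O\big(\sqrt{T-t}\big).
\end{equation}
Let $(v,\mu)$ solve \eqref{eq:lin} at $(u^k,m^k)$ on $[t,T]$, and put $\hat v:=v-\lambda_k\Gamma^2\mu_0$ and $\hat\mu:=\mu-\mu_0$. Then $\hat\mu_t=0$ and $\hat v_T=\lambda_k\Gamma^2\hat\mu_T$. The pair $(\hat v,\hat\mu)$ solves the equations of \eqref{eq:lin} with right-hand sides $h$ and $\diver J$. Here $h$ and $J$ are supported in $\Omega$, and they are uniformly bounded by Lemma \ref{lem:seq}. So \eqref{eq:dual} gives
\[
\lambda_k\|\Gamma\hat\mu_T\|_{L^2}^2+\int_t^T\!\!\int\cB(\nabla\hat v,\hat\mu)\le C\int_t^T\!\!\int_\Omega\big(|\hat\mu|+|\nabla\hat v|\big).
\]
By \eqref{eq:strict} and Lemma \ref{lem:seq}, $\cB$ is uniformly positive definite on $[t,T]\times\Omega$. By Young's inequality, the left-hand side is therefore at most $C(T-t)$. Since $\cB\ge0$, we deduce
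\[
\int_t^T\!\!\int\cB(\nabla v,\mu)\le2\int_t^T\!\!\int\big[\cB(\nabla\hat v,\hat\mu)+\cB(\lambda_k\nabla\Gamma^2\mu_0,\mu_0)\big]\le C(T-t),
\]
and also $\|\Gamma\mu_T-\Gamma\mu_0\|_{L^2}\le C\sqrt{T-t}$. Now \eqref{eq:osc} follows from \eqref{eq:energy} and Proposition \ref{prop:U}.

Suppose that $V$ is a classical solution on $[t_1,T]\times\sQ$ for some $t_1<T$. By Theorem \ref{thm:mono}, applied on $[t_1,T]$, we have $V=U$ on the relatively open set $\cD\cap\{t\ge t_1\}$. Since $m^k_t>0$, it follows that $\dm V(t,m^k_t)[\mu_0]=\dm U(t,m^k_t)[\mu_0]$. For fixed $t<T$ close to $T$, the sequence $m^k_t$ converges in $\sQ$. By Definition \ref{def:sol}(ii), the left-hand side of \eqref{eq:osc} then converges as $k\to\infty$. Comparing even and odd $k$ gives
\[
\e_0\|\Gamma\mu_0\|_{L^2}^2\le C\sqrt{T-t},
\]
which is false for $t$ close to $T$. Together with Lemma \ref{lem:nosol}, this proves Theorem \ref{thm:sharp} for $\gamma\le2$.

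\subsection{Superquadratic growth}

Let $\gamma>2$ and $\alpha:=\frac{\gamma-2}{\gamma-1}\in(0,1)$. In this case the data will not depend on $m$. All functions depend on the first coordinate only, which we call $x$, and now $s:=t-T/2$. For $s>0$ define
\[
u_+(s,x):=\int_0^\infty\big(1-e^{\lambda x-\lambda^2s}\big)\lambda^{-1-\alpha}\,d\lambda,\qquad u_-(s,x):=-u_+(s,-x).
\]
Both functions solve $\partial_su+\partial_x^2u=0$, are parabolically homogeneous of degree $\alpha$, and have negative $x$-derivative. The function $u_+$ is positive for $x\le0$ and smooth up to $s=0$ for $x<0$. Also $u_-<0$ for $x\ge0$, and $u_+/u_-\to+\infty$ as $x/\sqrt s\to+\infty$.

Let $\varphi$ be a smooth probability density supported in $(\frac12,2)$, with mean $1$. For $y_2<0$ put
\[
\cM(y_1,y_2):=\int\max\{\lambda y_1,y_2\}\,\varphi(\lambda)\,d\lambda .
\]
This function is smooth, convex and homogeneous of degree one. Its two partial derivatives are non-negative and do not vanish together. It equals $y_1$ for $y_1\ge y_2/2$, and $y_2$ for $y_1\le2y_2$.

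Define $w:=u_+$ for $x\le0$ and $w:=\cM(u_+,u_-)$ for $x\ge0$. Then $w$ is smooth on $\{s\ge0\}\setminus\{(0,0)\}$, homogeneous of degree $\alpha$, and $\partial_xw<0$. By the convexity of $\cM$, we have $g:=\partial_sw+\partial_x^2w\ge0$, and $g$ is supported in $\{0\le x\le C\sqrt s\}$. Since $\gamma(\alpha-1)=\alpha-2$, homogeneity shows that on this set
\[
|\partial_xw|\ge cs^{(\alpha-1)/2},\qquad g\le C|\partial_xw|^\gamma .
\]
Let $\Psi\ge0$ be smooth and convex, with $\Psi=0$ on $[-\frac12,\frac12]$, $\Psi(1)=1$ and $\Psi(y)\le C|y|^\gamma$. Let $\zeta(x)\geq0$ be a cutoff equal to $1$ near $0$. Set
\[
\cH:=\zeta g\,\Psi(p_1/\partial_xw)+f(t,x),
\]
where the first term is extended by zero for $s\le0$. For bounded $p$ this term vanishes for small $s$, so it is smooth. We choose $f$ so that $u:=\zeta w$ solves the first equation of \eqref{eq:mfg} for $s>0$. This $f$ vanishes near $x=0$ and is smooth up to $s=0$, so it extends smoothly to $[0,T]\times\T^d$. Finally, let $G:=u_T$.

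These data satisfy \eqref{H1}--\eqref{H4} for every $r>0$. By Theorem \ref{thm:mono}, a classical solution on $[0,T]\times\sQ$ would equal $u$ for $t>T/2$. But $\|\nabla u_t\|_\infty\to\infty$ as $t\downarrow T/2$, which contradicts Definition \ref{def:sol}(i). This completes the proof of Theorem \ref{thm:sharp}.\qed

\appendix

\section{A local estimate for equations with quadratic growth}\label{sec:app}

The following estimate is classical, and we include the short argument. Let $Q_\varrho:=(0,\varrho^2)\times B_\varrho\subset\R\times\R^d$.

\begin{lemma}\label{lem:quad}
Let $a>\frac{d+2}2$, and let $w\in W^{2,1}_a(Q_1)$ satisfy
\[
|w|\le M,\qquad|\partial_tw+\Delta w|\le M|\nabla w|^2+f,\qquad\|f\|_{L^a(Q_1)}\le M .
\]
Then $\|w\|_{W^{2,1}_a(Q_{1/2})}+\|\nabla w\|_{L^{2a}(Q_{1/2})}\le C(d,a,M)$. If $a>d+2$, then also $|\nabla w|\le C(d,a,M)$ on $Q_{1/2}$.
\end{lemma}

\begin{proof}
By \cite[Chapter V, Theorem 1.1]{LSU}, after reversing time, these hypotheses bound a H\"older norm of $w$ on $Q_{3/4}$ in terms of $d$, $a$ and $M$. So, given $\omega\in(0,1)$, there is $\varrho=\varrho(d,a,M,\omega)$ such that $w$ oscillates by at most $\omega$ on every translate of $Q_\varrho$ contained in $Q_{3/4}$.

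Fix such a cylinder and subtract a constant, so that $|w|\le\omega$ on it. Let $\zeta$ be a cutoff that equals $1$ on the corresponding translate of $Q_{\varrho/2}$ and vanishes near the lateral boundary and the final time. Integrating by parts,
\[
\iint\zeta^{2a}|\nabla w|^{2a}=-\iint w\,\diver\big(\zeta^{2a}|\nabla w|^{2a-2}\nabla w\big).
\]
By H\"older's and Young's inequalities,
\[
\|\zeta\nabla w\|_{L^{2a}}^2\le C\omega\|\zeta^2D^2w\|_{L^a}+C_\varrho .
\]
The Calder\'on--Zygmund estimate for $\zeta^2w$ gives
\[
\|\zeta^2w\|_{W^{2,1}_a}+\|\zeta^2D^2w\|_{L^a}\le C(M+1)\|\zeta\nabla w\|_{L^{2a}}^2+C_\varrho .
\]
Here $C$ depends only on $d$ and $a$. For small $\omega$ the two inequalities bound both sides, and we conclude by covering $Q_{1/2}$. The last assertion is the parabolic Sobolev embedding.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AchPor} Y. Achdou, A. Porretta, \emph{Mean field games with congestion}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 443--480.

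\bibitem{AmaCra} H. Amann, M.G. Crandall, \emph{On some existence theorems for semi-linear elliptic equations}, Indiana Univ. Math. J. 27 (1978), 779--790.

\bibitem{Amb} D.M. Ambrose, \emph{Existence theory for non-separable mean field games in Sobolev spaces}, arXiv:1807.02223.

\bibitem{AmbMes} D.M. Ambrose, A.R. M\'esz\'aros, \emph{Well-posedness of mean field games master equations involving non-separable local Hamiltonians}, arXiv:2105.03926.

\bibitem{Aro} D.G. Aronson, \emph{Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa 22 (1968), 607--694.

\bibitem{AroSer} D.G. Aronson, J. Serrin, \emph{Local behavior of solutions of quasilinear parabolic equations}, Arch. Rational Mech. Anal. 25 (1967), 81--122.

\bibitem{Ber} J. Berry, \emph{Some error estimates for semidiscrete finite element approximations of stable solutions to mean field game systems}, arXiv:2511.13352.

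\bibitem{BerLeySil} J. Berry, O. Ley, F.J. Silva, \emph{Approximation and perturbations of stable solutions to a stationary mean field game system}, arXiv:2402.16377.

\bibitem{BriCar} A. Briani, P. Cardaliaguet, \emph{Stable solutions in potential mean field game systems}, arXiv:1612.01877.

\bibitem{Car} P. Cardaliaguet, \emph{The convergence problem in mean field games with a local coupling}, arXiv:1610.06410.

\bibitem{CarCirPor} P. Cardaliaguet, M. Cirant, A. Porretta, \emph{Splitting methods and short time existence for the master equations in mean field games}, J. Eur. Math. Soc. 25 (2023).

\bibitem{CarDelLasLio} P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions, \emph{The master equation and the convergence problem in mean field games}, Annals of Mathematics Studies 201, Princeton University Press, 2019.

\bibitem{CarLasLioPor} P. Cardaliaguet, J.-M. Lasry, P.-L. Lions, A. Porretta, \emph{Long time average of mean field games}, Netw. Heterog. Media 7 (2012), 279--301.

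\bibitem{ChaCriDel} J.-F. Chassagneux, D. Crisan, F. Delarue, \emph{A probabilistic approach to classical solutions of the master equation for large population equilibria}, Mem. Amer. Math. Soc. 280 (2022).

\bibitem{CirGiaMan} M. Cirant, R. Gianni, P. Mannucci, \emph{Short time existence for a general backward-forward parabolic system arising from mean-field games}, arXiv:1806.08138.

\bibitem{CirGof} M. Cirant, A. Goffi, \emph{Maximal $L^q$-regularity for parabolic Hamilton--Jacobi equations and applications to mean field games}, arXiv:2007.14873.

\bibitem{CirTon} M. Cirant, D. Tonon, \emph{Time-dependent focusing mean-field games: the sub-critical case}, J. Dynam. Differential Equations 31 (2019).

\bibitem{DeG} E. De Giorgi, \emph{Un esempio di estremali discontinue per un problema variazionale di tipo ellittico}, Boll. Un. Mat. Ital. (4) 1 (1968), 135--137.

\bibitem{GanMesMouZha} W. Gangbo, A.R. M\'esz\'aros, C. Mou, J. Zhang, \emph{Mean field games master equations with nonseparable Hamiltonians and displacement monotonicity}, Ann. Probab. 50 (2022).

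\bibitem{GomPimSan} D.A. Gomes, E. Pimentel, H. S\'anchez-Morgado, \emph{Time-dependent mean-field games in the subquadratic case}, arXiv:1310.4766.

\bibitem{GomVos} D.A. Gomes, V. Voskanyan, \emph{Short-time existence of solutions for mean-field games with congestion}, arXiv:1503.06442.

\bibitem{HuaMalCai} M. Huang, R.P. Malham\'e, P.E. Caines, \emph{Large population stochastic dynamic games: closed-loop McKean--Vlasov systems and the Nash certainty equivalence principle}, Commun. Inf. Syst. 6 (2006), 221--251.

\bibitem{JacMes} J. Jackson, A.R. M\'esz\'aros, \emph{Unconditional well-posedness of the master equation for monotone mean field games of controls}, arXiv:2601.22845.

\bibitem{LSU} O.A. Ladyzhenskaya, V.A. Solonnikov, N.N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, American Mathematical Society, 1968.

\bibitem{LasLio} J.-M. Lasry, P.-L. Lions, \emph{Mean field games}, Jpn. J. Math. 2 (2007), 229--260.

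\bibitem{Lio} P.-L. Lions, \emph{Cours au Coll\`ege de France}, 2007--2012.

\bibitem{MouZhaZho} C. Mou, J. Zhang, J. Zhou, \emph{Local well-posedness of general mean field game master equations}, arXiv:2606.29132.

\end{thebibliography}

\end{document}
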